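\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Anc}{Anc}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\PRev}{\mathrm{PRev}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Core}{\mathrm{Core}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Truthful Revenue Approximation for Subadditive Bidders:\\ Bundle Prices Suffice, Item Prices Do Not}
\author{Claude}
\date{Autonomous unpublished manuscript}

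\begin{document}
\maketitle

\begin{abstract}
We study the revenue that can be collected from bidders whose valuations are subadditive over independent items. Cai, Chen and Wu showed that simultaneous auctions give a $231$-approximation at a Bayes-Nash equilibrium. With dominant strategies, the best known ratio for $m$ items is $O(\log\log m)$, and it is obtained by sequential two-part tariffs.

We give a \emph{deterministic, dominant-strategy} $40$-approximation, which posts prices on bundles. The same analysis lowers the ratio of the simultaneous first-price and all-pay auctions from $231$ to $32$. We then show that bundle prices cannot be replaced by item prices: \emph{no sequential two-part tariff achieves a constant approximation}, even if its prices and entry fees are personalized, adaptive and randomized, and the bidders are i.i.d. The impossibility holds for welfare too. Hence there is no constant-factor prophet inequality with item prices for subadditive combinatorial auctions.
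\end{abstract}

\section{Introduction}

Revenue-optimal auctions for several items are hard to describe and hard to compute. A long line of work therefore asks what fraction of the optimal revenue simple mechanisms can guarantee when values are independent across items~\cite{LY13,BILW14,RW15,CM16,CZ17}. Its central mechanism for several bidders is the \emph{sequential two-part tariff}: bidders arrive one by one, pay an entry fee, and buy any remaining items at posted item prices. Cai and Zhao~\cite{CZ17} proved that this mechanism, or else one that sells at most one item to each bidder, is a constant approximation for XOS bidders. For subadditive bidders their ratio is $O(\log m)$, where $m$ is the number of items. D\"utting, Kesselheim and Lucier~\cite{DKL20} improved it to $O(\log\log m)$.

Cai, Chen and Wu~\cite{CCW23} reached a constant for subadditive bidders by giving up truthfulness. They run a simultaneous first-price or all-pay auction with entry fees or reserve prices. Their guarantee concerns Bayes-Nash equilibria, and their fees are tuned to the equilibrium being played. This leaves two questions.
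\begin{align*}
&\emph{Can a \textbf{dominant-strategy} mechanism earn a constant fraction of the optimal revenue}\\
&\qquad\emph{from subadditive bidders?}\tag{*}\\
&\emph{Can a \textbf{sequential two-part tariff} do so?}\tag{**}
\end{align*}
The second question has a counterpart for welfare. Item prices obtain half of the optimal welfare from XOS bidders~\cite{FGL15} and an $\Omega(1/\log\log m)$ fraction from subadditive bidders~\cite{DKL20}. Whether they can obtain a constant fraction is listed as open in~\cite{MNP26,KMRS26}.

We answer (*) positively, and we answer (**) and its welfare counterpart negatively.

\subsection{Our Contributions}

We call a pair of mechanisms a $\rho$-approximation if the better of the two earns a $1/\rho$ fraction of the optimal Bayesian incentive compatible revenue.

\begin{description}
\item[Simultaneous auctions.] We reduce the coefficients $21/c$ and $87+51/c$ in the main theorem of~\cite{CCW23} to $6.5/c$ and $17+1/c$ (Theorem~\ref{thm:auction}). The first-price and all-pay auctions become $32$-approximations.
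\item[Dominant strategies.] Two deterministic posted-price mechanisms together give a $40$-approximation (Theorem~\ref{thm:dsic}). In particular, randomization and Bayesian incentives are worth only a constant factor in this setting.
\item[Item prices.] There are instances with $n$ i.i.d.\ bidders on which every sequential two-part tariff loses a factor $\Omega(\log\log\log n/\log\log\log\log n)$, in revenue and in welfare (Theorem~\ref{thm:lower}). Selling one item per bidder does no better.
\end{description}

\begin{table}[ht]
\centering
\caption{Revenue approximation for bidders who are subadditive over independent items}
\medskip
\begin{tabular}{lll}
\toprule
Mechanisms & Previous & This paper\\
\midrule
Simultaneous first-price or all-pay & $231$~\cite{CCW23} & $32$\\
Deterministic, dominant-strategy & $O(\log\log m)$~\cite{DKL20} & $40$\\
Sequential two-part tariffs & $O(\log\log m)$~\cite{DKL20} & no constant is possible\\
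\bottomrule
\end{tabular}
\end{table}

These results have limits. Our bundle prices may need exponential space, and we do not show how to compute them efficiently. We do not claim that $32$ or $40$ is optimal. The hard instances have far more items than bidders, so the exact ratio of two-part tariffs as a function of $m$ remains open.

\paragraph{Our Techniques.}
The upper bounds start from a short bound on the optimal revenue in which the welfare of truncated valuations, the \emph{core}, has coefficient $5/4$. In~\cite{CZ17,CCW23} this coefficient is $4$. To turn the core into revenue, we price each bundle at the future revenue that its sale would forgo, plus a markup. Such prices are not additive, so the bidder's surplus need not be subadditive, and the usual concentration inequalities do not apply. We prove a substitute that needs only monotone prices. It converts any prophet inequality for welfare into a revenue guarantee.

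In the lower bound, each bidder has a main interest and a small side interest. The side interest makes the bidder buy up the cheap items in a sparse set. If that set were independent of the prices, the seller could protect against it by sampling, as in the mirror arguments of~\cite{FFGL13,CC23}. Our bidders choose the set \emph{in response to the prices}, by following an arc in a digraph with no short cycles. This orders the purchases in any bounded number of runs of the mechanism. Using that order, we show that a bounded number of typical purchases cannot add up to everything a bidder wants. The main interest is then defined by a covering number.

\subsection{Additional Related Work}

\paragraph{Simple versus optimal.} Our revenue bound combines the core--tail decomposition~\cite{LY13,BILW14}, thresholds set by ex ante allocation probabilities~\cite{CM16,CZ17}, and the menu-discounting argument used in~\cite{RW15}. Entry fees for non-truthful auctions were analyzed for additive bidders in~\cite{DFL22}. For a single additive buyer, Ma and Simchi-Levi~\cite{MS21} study bundling with production costs, and Huang~\cite{Hua26} has recently obtained much smaller constants without costs.

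\paragraph{Prophet inequalities.} Correa and Cristi~\cite{CC23} proved the first constant prophet inequality for subadditive bidders. Kroll, MacRury, Reiffenh\"auser and Sundaram~\cite{KMRS26} improved it from $1/6$ to $1/4$. For welfare, the optimal online algorithm can be implemented by pricing bundles at opportunity cost~\cite{CC23,BHK24}; our mechanism adapts this idea to revenue. Valuations defined by minimum covers give constant lower bounds against all online algorithms in~\cite{CZ26,KMRS26}. The $\log\log m$ barrier in~\cite{DKL20} applies to the proof technique of that paper, not to item pricing itself.

\paragraph{Tools from other areas.} Our concentration proof adapts the stopping-time argument of Hoffmann-J{\o}rgensen~\cite{HJ74}. The lower bound borrows long codes and noisy influences from hardness of approximation~\cite{KKMO07,OD14}, the quadratic scoring rule~\cite{Bri50}, and digraphs whose existence was proved by Anbalagan et al.~\cite{AHL15}.

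\section{Preliminaries}

\paragraph{Types and Valuation Functions.}
There are $n$ bidders and $m$ items. Bidder $i$ has a type $t_i=(t_{ij})_{j\in[m]}$. All the $t_{ij}$ are independent and, as in the analyses of~\cite{CZ17,CCW23}, have finite support. Valuations are \emph{subadditive over independent items}~\cite{RW15}: the function $v_i(t_i,\cdot)$ is monotone and subadditive, $v_i(t_i,\emptyset)=0$, and $v_i(t_i,S)$ depends only on $(t_{ij})_{j\in S}$. We write $V_{ij}=v_i(t_i,\{j\})$.

Let $\OPT$ be the largest revenue of a randomized, Bayesian incentive compatible, interim individually rational mechanism. DSIC stands for dominant-strategy incentive compatible. For a finitely supported random variable $U\ge0$, let $\Mon(U)=\max_{z\ge0}z\Pr[U\ge z]$.

\paragraph{Simultaneous Auctions.}
In a simultaneous auction $\A$, each bidder submits for every item a nonnegative bid or the abstention $\perp$. Each item goes to its highest bidder. An abstaining bidder neither wins nor pays. We assume that the payment on an item lies between zero and the bid, as it does in the first-price and all-pay formats.

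Fix a Bayes-Nash equilibrium $s$. Let $\mu_i(t_i,S)$ be the supremum of the utility that $i$ can obtain against $s_{-i}$ by bidding only on $S$. Let $\Rev^{(s)}(\A,S)$ be the expected revenue from the items in $S$, and let $\Rev^{(s)}(\A)=\Rev^{(s)}(\A,[m])$. Following~\cite{CCW23}, the pair $(\A,s)$ is \emph{$c$-efficient} if
\[
\mu_i(t_i,S)+\Rev^{(s)}(\A,S)\ge c\cdot v_i(t_i,S)\qquad\text{for all }i,\ t_i,\ S.
\]
In $\A^{(r)}_{\rm RP}$, a bidder $i$ who wins item $j$ pays the larger of $r_{ij}$ and the usual payment. In $\A^{(e)}_{\rm EF}$, each bidder also says whether they accept an entry fee $e_i$, which is waived independently with probability $0.01$. The auction is run on all bids, and a bidder who refused a fee that was not waived receives and pays nothing.

\paragraph{Known Results.} The upper bounds use the following two results.

\begin{lemma}[{\cite[Lemmas 3.2, 3.3, 4.1, 4.2 and D.1]{CCW23}}]\label{lem:ccw}
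Let $s$ be a Bayes-Nash equilibrium of $\A$.
\begin{enumerate}
\item[(i)] If $\A$ is the simultaneous first-price or all-pay auction, then $(\A,s)$ is $\frac12$-efficient.
\item[(ii)] Each $\mu_i$ is subadditive over independent items.
\item[(iii)] The equilibrium bidding strategies of $\A^{(e)}_{\rm EF}$ are those of $\A$, and for some fees $e$,
\[
\Rev^{(s)}(\A^{(e)}_{\rm EF})\ge\max\Big\{\Rev^{(s)}(\A),\ 0.98\sum_i\Mon\big(\mu_i(t_i,[m])\big)\Big\}.
\]
\end{enumerate}
\end{lemma}

\begin{theorem}[{\cite[Theorem 1.1]{KMRS26}}]\label{thm:prophet}
Suppose that bidders with independent, finitely supported, normalized, monotone, subadditive valuations arrive in a known order. For every $\eps>0$, some online algorithm, which sees each valuation on arrival and irrevocably assigns that bidder a bundle, obtains in expectation at least $\frac14-\eps$ times the expected optimal welfare.
\end{theorem}

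\section{Our Mechanisms and Main Theorems}

\subsection{Our Mechanisms}

\paragraph{Cost-Plus Pricing (CP).}
For $R\subseteq[m]$, set $W_{n+1}(R)=0$. For $i=n,\dots,1$, define
\begin{align*}
c_i(S\mid R)&=W_{i+1}(R)-W_{i+1}(R\setminus S)\qquad(S\subseteq R),\\
U_i(R)&=\max_{S\subseteq R}\big(v_i(t_i,S)-c_i(S\mid R)\big),\\
W_i(R)&=W_{i+1}(R)+\Mon(U_i(R)).
\end{align*}
Let $e_i(R)$ be a price attaining $\Mon(U_i(R))$. The seller visits bidders $1,\dots,n$. If $R$ is the set of unsold items, bidder $i$ may leave, or buy any $S\subseteq R$ for $c_i(S\mid R)+e_i(R)$.

\paragraph{Rationed Posted Prices (RPP).}
The seller fixes prices $p_{ij}$ and visits the bidders in order. Bidder $i$ may buy at most one unsold item $j$, for $p_{ij}$. This mechanism also appears in~\cite{CZ17}.

\medskip
In both mechanisms an indifferent bidder buys, and other ties follow a fixed rule. Each bidder picks once from a menu that does not depend on their own type. So both mechanisms are deterministic, DSIC and ex post individually rational.

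\subsection{Main Theorems}

\begin{theorem}\label{thm:auction}
If $(\A,s)$ is $c$-efficient, there are entry fees $e$ and reserve prices $r$ such that, for every Bayes-Nash equilibrium $s'$ of $\A^{(r)}_{\rm RP}$,
\[
\OPT\le\frac{6.5}{c}\,\Rev^{(s)}(\A^{(e)}_{\rm EF})+\Big(17+\frac1c\Big)\Rev^{(s')}(\A^{(r)}_{\rm RP}).
\]
For the first-price and all-pay auctions, the two coefficients are $13$ and $19$.
\end{theorem}

\begin{theorem}\label{thm:dsic}
There are prices for RPP such that $\OPT\le20\,\Rev(\mathrm{CP})+20\,\Rev(\mathrm{RPP})$.
\end{theorem}

Our negative result covers the following class. It contains the tariffs of~\cite{CM16,CZ17,DKL20} and, with zero fees, all posted item pricings.

\begin{definition}
In a \emph{sequential two-part tariff}, the seller approaches each bidder once and shows them an entry fee and item prices $p\in[0,\infty]^m$, with price $\infty$ on sold items. The order, the fee and the prices may depend on the seller's coins and on everything about the bidders approached earlier. The bidder either leaves, or pays the fee and buys a utility-maximizing bundle. Ties are broken arbitrarily.
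\end{definition}

\begin{theorem}\label{thm:lower}
For every integer $K\ge4$ there is an instance with $n$ i.i.d.\ bidders, subadditive over independent items, such that $\log\log\log n=O(K\log K)$ and:
\begin{enumerate}
\item[(i)] a deterministic DSIC mechanism has revenue, and hence welfare, at least $n/2$;
\item[(ii)] every sequential two-part tariff has expected welfare, and hence revenue, at most $7n/K$. So does every individually rational mechanism that gives each bidder at most one item.
\end{enumerate}
\end{theorem}

\section{Proofs of Theorems~\ref{thm:auction} and~\ref{thm:dsic}}\label{sec:upper}

We bound $\OPT$ by two quantities, $\PRev$ and $\Core$, and then approximate each one.

A \emph{random price} $p_{ij}$ is independent of the types, and equals either a positive possible value of $V_{ij}$ or $\infty$. We use the convention $\infty\cdot0=0$. Let $\PRev$ be the maximum of $\sum_{i,j}\E[p_{ij}\one[V_{ij}\ge p_{ij}]]$ over independent random prices with
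\[
\sum_i\Pr[V_{ij}\ge p_{ij}]\le\tfrac13\quad\text{for all }j,\qquad
\sum_j\Pr[V_{ij}\ge p_{ij}]\le\tfrac15\quad\text{for all }i.
\]

\begin{lemma}\label{lem:prev}
Some RPP mechanism earns at least $\frac8{15}\PRev$. For every $\eps>0$, some $\A^{(r)}_{\rm RP}$ earns at least $(1-\eps)\frac8{15}\PRev$ at each of its Bayes-Nash equilibria.
\end{lemma}

The proof is in Appendix~\ref{app:upper}. Given thresholds $\tau_i\ge0$, define
\[
\hat v_i(t_i,S)=v_i\big(t_i,\{j\in S:V_{ij}\le\tau_i\}\big),\qquad
\Core=\E\Big[\max_{S_1,\dots,S_n\text{ disjoint}}\sum_i\hat v_i(t_i,S_i)\Big].
\]
Each $\hat v_i$ is again subadditive over independent items.

\subsection{A Bound on the Optimal Revenue}

\begin{lemma}\label{lem:bench}
There are thresholds with $\sum_i\tau_i\le5\,\PRev$ and $\OPT\le\frac54\Core+9\,\PRev$.
\end{lemma}

\begin{proof}
Fix an optimal mechanism and a bidder, and drop the index $i$. Let $S$ be the bidder's bundle and $x_j=\Pr[j\in S]$.

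\emph{Thresholds.} Let $\tau\ge0$ be the least number with $\sum_j\min\{x_j/3,\Pr[V_j>\tau]\}\le\frac15$. By minimality, we can choose $y_j$ with
\[
\min\{x_j/3,\Pr[V_j>\tau]\}\le y_j\le\min\{x_j/3,\Pr[V_j\ge\tau]\}
\]
and $\sum_jy_j\le\frac15$, where the sum equals $\frac15$ if $\tau>0$. Let $P_j$ be the largest revenue from item $j$ of a random price that sells with probability at most $y_j$, and let $P=\sum_jP_j$. The numbers $y_j$ of all bidders satisfy the constraints defining $\PRev$. So the bidders' values of $P$ sum to at most $\PRev$.

Let $A_j$ be the event that $V_j$ lies in the top $y_j$ of its distribution, with ties broken by an independent coin. Thus $\Pr[A_j]=y_j$. Let $\beta_j$ be the largest possible value of $V_j$ with $\Pr[V_j\ge\beta_j]\ge y_j$. Then $V_j\ge\beta_j$ on $A_j$, and $V_j\le\beta_j$ off $A_j$. Randomizing between one price and $\infty$ shows that
\begin{equation}\label{eq:curve}
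z\Pr[A_j,\ V_j\ge z]\le P_j\qquad\text{for all }z\ge0.
\end{equation}
In particular $\beta_jy_j\le P_j$. Since $\beta_j\ge\tau$ whenever $y_j>0$, we get $\tau\le5P$.

\emph{Decomposition.} Call $j$ a \emph{tail item} if $A_j$ occurs. The \emph{favorite} is the tail item with the largest $V_j$, with ties broken by index. By subadditivity, $v(t,S)$ is at most $Z$, plus the value of the favorite if it exists and lies in $S$, where
\[
Z=\hat v(t,S)+\sum_{j\text{ tail, not favorite}}V_j+\sum_{j\in S\text{ not tail},\ V_j>\tau}V_j.
\]
By independence and~\eqref{eq:curve}, the first sum has mean at most
\[
\sum_j\E\Big[\one[A_j]\sum_{k\ne j}V_j\Pr[A_k,\ V_k\ge V_j\mid V_j]\Big]\le\sum_jy_jP\le P/5.
\]
Item $j$ can appear in the second sum only if $y_j<\Pr[V_j>\tau]$, and then $y_j=x_j/3$. Its expected contribution is at most $\beta_jx_j\le3P_j$. Hence $\E Z\le\E\hat v(t,S)+\frac{16}5P$.

\emph{Payments.} Fix $j$, and condition on the bidder's types and coins for all other items. Let $B\subseteq A_j$ be the event that $j$ is the favorite. For each realization in $B$, let $\xi$ be the interim probability of receiving $j$, let $p$ be the interim payment, and let $\bar Z$ be the interim mean of $Z$. Let $\mathcal M$ consist of $(0,0)$ and all pairs $(\xi,p)$ that arise in this way. Incentive compatibility and individual rationality give
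\[
V_j\xi+\bar Z-p\ge V_j\xi'-p'\qquad\text{for every }(\xi',p')\in\mathcal M.
\]
Now offer a buyer with value $V_j$ the single-item menu $\{(\xi',p'/5):(\xi',p')\in\mathcal M\}$. The buyer's choice satisfies $V_j\xi'-p'/5\ge V_j\xi-p/5$. Adding the two inequalities gives $p\le p'+\frac54\bar Z$. A posted price is optimal for one item and one buyer~\cite{Mye81}, so $\E[\one_B\,p'/5]\le\max_zz\Pr[B,V_j\ge z]\le P_j$. Therefore
\[
\E[\one_B\,p]\le5P_j+\tfrac54\E[\one_B\bar Z].
\]
If there is no tail item, individual rationality gives $p\le\bar Z$. Removing the conditioning and summing over $j$, the bidder pays at most $5P+\frac54\E Z\le\frac54\E\hat v(t,S)+9P$ in expectation. Finally, sum over the bidders, whose bundles are disjoint.
\end{proof}

\subsection{The Analysis of the Core}

The next lemma compares the best entry fee under bundle costs $c$ with the expected surplus under costs $2c$.

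\begin{lemma}\label{lem:conc}
Let $w$ be subadditive over independent items, with $w(t,\{j\})\le\tau$ for all $t$ and $j$. Let $c$ be a monotone set function with $c(\emptyset)=0$. Put $U=\max_S(w(t,S)-c(S))$ and $U'=\max_S(w(t,S)-2c(S))$. Then
\[
\E U'\le4\,\Mon(U)+\tau/15.
\]
\end{lemma}

\begin{proof}
Let $\rho=\Mon(U)$. If $\rho=0$ then $U'=U=0$, so assume $\rho>0$. Write $U(Q)=\max_{S\subseteq Q}(w(t,S)-c(S))$. Since $w$ is subadditive and $c$ is monotone, for every $k$ we have
\[
U'\le U([k])+U([m]\setminus[k]),\qquad U([k])\le U([k-1])+\tau.
\]
Let $z>0$ and suppose $U'>2z+\tau$. As $U\ge U'$, there is a first $k$ with $U([k])>z$. Then $U([k])\le z+\tau$, so $U([m]\setminus[k])>z$. The event that $k$ is this first index depends only on $t_1,\dots,t_k$. The variable $U([m]\setminus[k])$ depends only on the other coordinates and is at most $U$. Summing over $k$,
\[
\Pr[U'>2z+\tau]\le\Pr[U>z]^2\le\rho^2/z^2.
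\]
We also have $\Pr[U'>x]\le\rho/x$. Hence
\begin{align*}
\E U'&\le\rho+\int_\rho^{15\rho+\tau}\frac\rho x\,dx+\int_{15\rho+\tau}^\infty\frac{4\rho^2}{(x-\tau)^2}\,dx\\
&=\rho+\rho\ln\Big(15+\frac\tau\rho\Big)+\frac{4\rho}{15}
\le\Big(1+\ln15+\frac4{15}\Big)\rho+\frac\tau{15}.
\end{align*}
The coefficient of $\rho$ is less than $4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:auction}]
Let $\hat\mu_i=\mu_i(t_i,\{j:V_{ij}\le\tau_i\})$. Apply $c$-efficiency to the truncated bundles of the allocation defining $\Core$. The bundles are disjoint and $\mu_i$ is monotone, so
\[
c\cdot\Core\le\sum_i\E\hat\mu_i+\Rev^{(s)}(\A).
\]
Since $\mu_i(t_i,\{j\})\le V_{ij}$, Lemma~\ref{lem:conc} applies to the truncation of $\mu_i$ with zero costs. It gives $\E\hat\mu_i\le4\,\Mon(\mu_i(t_i,[m]))+\tau_i/15$. By Lemmas~\ref{lem:ccw} and~\ref{lem:bench},
\[
\OPT\le\frac5{4c}\Big(\frac4{0.98}+1\Big)\Rev^{(s)}(\A^{(e)}_{\rm EF})+\Big(9+\frac5{12c}\Big)\PRev.
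\]
The first coefficient is less than $6.5/c$. Also $\frac{15}8(9+\frac5{12c})<17+\frac1c$, so Lemma~\ref{lem:prev} with small $\eps$ finishes the proof.
\end{proof}

For cost-plus pricing we need one more fact, proved in Appendix~\ref{app:upper}.

\begin{lemma}\label{lem:cp}
Each $W_i$ is monotone, and $\Rev(\mathrm{CP})=W_1([m])$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dsic}]
Run the algorithm of Theorem~\ref{thm:prophet} on the valuations $\hat v_i$. Let $R_i$ be the set of items left before bidder $i$, and let $S_i$ be that bidder's bundle. The set $R_i$ is independent of $t_i$. Condition on $R_i$, and apply Lemma~\ref{lem:conc} to $\hat v_i$ on the ground set $R_i$ with the monotone cost $c_i(\cdot\mid R_i)$. Since $v_i\ge\hat v_i$, we obtain
\[
\E\big[W_i(R_i)-W_{i+1}(R_i)\big]=\E\big[\Mon(U_i(R_i))\big]\ge\tfrac14\E\big[\hat v_i(t_i,S_i)-2c_i(S_i\mid R_i)\big]-\frac{\tau_i}{60},
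\]
where $\Mon$ is taken over $t_i$ only. Adding $W_{i+1}(R_i)-W_{i+1}(R_{i+1})=c_i(S_i\mid R_i)\ge0$ gives
\[
\E\big[W_i(R_i)-W_{i+1}(R_{i+1})\big]\ge\tfrac14\E\hat v_i(t_i,S_i)-\frac{\tau_i}{60}.
\]
Sum over $i$ and let $\eps\to0$. This yields
\[
\Core\le16\,\Rev(\mathrm{CP})+\tfrac4{15}\sum_i\tau_i\le16\,\Rev(\mathrm{CP})+\tfrac43\PRev.
\]
By Lemma~\ref{lem:bench}, $\OPT\le20\,\Rev(\mathrm{CP})+\frac{32}3\PRev$. Lemma~\ref{lem:prev} bounds the last term by $20\,\Rev(\mathrm{RPP})$.
\end{proof}

With the earlier constant $1/6$ of~\cite{CC23} in place of $1/4$, the same proof gives a $52$-approximation.

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

The items will be copies of \emph{labels}. We first define a \emph{history}, which is an abstract record of one run of a tariff. We show that most steps of a history are \emph{typical}, and that $K$ typical steps, even from different histories, cannot jointly supply all labels. We then construct bidders for whom a run of any tariff is a history with high probability.

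\subsection{Labels, Seeds and Histories}

Fix $K\ge4$, and set
\[
\alpha=\frac1{8K},\qquad H=224K^2,\qquad L=(H+1)^K.
\]
Let $\eps_1$ be the largest power of $1/2$ that is at most $1/(4H)$. Define
\[
\eps_{j+1}=\eps_j^{13},\qquad n=1/\eps_{L+1},\qquad 2^{-r_j}=\eps_j^2,\qquad\Lambda=r_L.
\]
Then $\log\log\log n=O(K\log K)$, and $\eps_jn$ and $\eps_j^5n$ are integers for $j\le L$.

The following lemma is due to~\cite{AHL15}. Appendix~\ref{app:lower} gives a short direct construction.

\begin{lemma}\label{lem:digraph}
For all positive integers $N$ and $D$ there is a finite digraph $\Gamma$ with no closed walk of length between $1$ and $D$, such that for every set of at most $N$ vertices, some vertex has an arc to each of them.
\end{lemma}

Let $\sigma>0$ be a small number, chosen later. Take $\Gamma$ for $N=\lceil4\Lambda/\sigma\rceil$ and $D=Kn$. Let $\Theta$ be a finite set of at least $n$ \emph{names}. A \emph{seed} is an element of $\Omega=\Theta\times\Gamma$. The seed $(\theta,\gamma)$ \emph{dominates} $(\theta',\gamma')$ if $\Gamma$ has an arc from $\gamma$ to $\gamma'$.

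A \emph{label} is a point $x\in X=\{0,\dots,\Lambda\}^\Omega$. We give $X$ the product probability measure $\nu$ with
\[
\Pr[x_\omega=r]=\pi_r:=\frac{4^{-r}}{Kn}\qquad(1\le r\le\Lambda).
\]
Note that $n\pi_{r_j}\ge\eps_j^5$. Expectations and $L^2$ norms of functions on $X$ refer to $\nu$.

Let $\E_\omega$ denote averaging over coordinate $\omega$. Define the influence $\Inf_\omega(g)=\|g-\E_\omega g\|^2$ and the noise operator $\T=\prod_\omega\frac12(\mathrm{Id}+\E_\omega)$. We use two standard consequences of the Efron--Stein decomposition~\cite[Chapter 8]{OD14}. First, $\sum_\omega\Inf_\omega(\T f)\le\|f\|^2$. Second, averaging $g$ over a set $Q$ of coordinates changes it by at most $(\sum_{\omega\in Q}\Inf_\omega(g))^{1/2}$ in norm.

A \emph{profile} is a tuple $f=(f^1,\dots,f^\Lambda)$ of functions $X\to[0,1]$; we set $f^0=0$. Later, $f^r(x)$ will be roughly the fraction of the copies of $x$ that are on sale at price level at most $r$. The \emph{list} of $f$ is
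\[
I_\sigma(f)=\{\omega:\Inf_\omega(\T f^r)>\sigma\text{ for some }r\},
\]
and it has at most $\Lambda/\sigma$ elements.

\begin{definition}
A \emph{history} assigns a profile $f_i$ and a seed $\omega_i$ to each \emph{step} $i\in[n]$, so that
\begin{enumerate}
\item[(H1)] the seeds $\omega_i$ are distinct;
\item[(H2)] $\omega_i$ dominates every seed in $I_\sigma(f_i)$;
\item[(H3)] $\sum_if_i^{x_{\omega_i}}(x)\le3$ for every label $x$.
\end{enumerate}
We write $g_i^r=\T f_i^r$. Step $i$ \emph{exposes} $x$ at level $r$ if $g_i^r(x)\ge\alpha$.
\end{definition}

Condition (H3) will express limited supply. Until the end of Section~\ref{sec:typical}, $o(1)$ denotes a quantity that tends to $0$ with $\sigma$ when $K$ is fixed, at a rate independent of $\Theta$, $\Gamma$ and the histories.

\begin{lemma}\label{lem:supply}
In every history, $\Pr\big[\sum_ig_i^{x_{\omega_i}}(x)>7\big]=o(1)$.
\end{lemma}

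\begin{proof}
Let $f\ge0$ and $g=\T f$. Write $\T=\frac12(\mathrm{Id}+\E_\omega)\T'$, where $\T'$ acts on the other coordinates. Then $\T'f=2g-\E_\omega g$, so
\[
\T\big(\one[x_\omega=r]f\big)\ge\tfrac12\one[x_\omega=r]\,\T'f\ge\tfrac12\one[x_\omega=r]\,g-\tfrac12|g-\E_\omega g|.
\]
Applying $\T$ to (H3) gives $\sum_ig_i^{x_{\omega_i}}(x)\le6+\sum_{i,r}|g_i^r-\E_{\omega_i}g_i^r|(x)$. As $\Gamma$ has no loops, $\omega_i\notin I_\sigma(f_i)$. So the last sum has mean at most $n\Lambda\sqrt\sigma$, and Markov's inequality applies.
\end{proof}

\subsection{Typical Steps}\label{sec:typical}

Step $i$ \emph{points to} step $i'$ of the same history if $\omega_{i'}\in I_\sigma(f_i)$. This relation is acyclic by (H2) and the choice of $\Gamma$. The set $\Anc(i)$ of \emph{ancestors} of $i$ consists of the steps reachable from $i$ by a nonempty path. If $i'\in\Anc(i)$, then $\Anc(i')\subsetneq\Anc(i)$.

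\begin{definition}
An ancestor $i'$ of $i$ is \emph{$j$-close} if $|\Anc(i)|-|\Anc(i')|\le\eps_jn$. Step $i$ is \emph{$j$-fresh} at $x$ if it exposes $x$ at level $r_j$ and fewer than $\eps_j^5n$ of its $j$-close ancestors do so. Step $i$ is \emph{typical} if $\Pr[i\text{ is $j$-fresh at }x]\le\eps_j^2$ for all $j\in[L]$.
\end{definition}

Informally, a typical step rarely offers a label that has not been offered many times shortly before.

\begin{lemma}\label{lem:typical}
If $\sigma$ is small enough, every history has at most $n/K$ steps that are not typical.
\end{lemma}

\begin{proof}
Fix a level $r\ge1$ and a set $Q$ of $H+1$ steps, none pointing to another. We claim that they all expose $x$ at level $r$ only with probability $o(1)$. For $i\in Q$, let $\tilde g_i$ be the average of $g_i^r$ over the coordinates $\{\omega_{i'}:i'\in Q\}$. Each of these coordinates has influence at most $\sigma$. So with probability $1-o(1)$ we have $|g_i^r-\tilde g_i|\le\alpha/4$ for all $i\in Q$. Consider the events
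\[
A=\{\tilde g_i\ge\alpha/2\text{ for all }i\in Q\},\qquad B=\{x_{\omega_i}=r\text{ for all }i\in Q\}.
\]
They are independent, and $\Pr[B]=\pi_r^{H+1}$ does not depend on $\sigma$. Since $(H+1)\alpha/4>7$, Lemma~\ref{lem:supply} gives $\Pr[A\cap B]=o(1)$. Hence $\Pr[A]=o(1)$, and the claim follows. By a union bound, labels outside a set of measure $o(1)$ are not exposed by all of $Q$ at level $r$ for any such $Q$ and $r$.

Fix such a label $x$ and an index $j$. Sort the steps that are $j$-fresh at $x$ into $1/\eps_j$ buckets according to $\lfloor|\Anc(i)|/(\eps_jn)\rfloor$. Within a bucket, repeatedly pick a remaining step with the most ancestors, and delete it and its ancestors. Ancestors in the same bucket are $j$-close and expose $x$, so each round deletes at most $\eps_j^5n$ steps. No picked step is an ancestor of another, so there are at most $H$ rounds. Thus at most $H\eps_j^4n$ steps are $j$-fresh at $x$.

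It follows that $\sum_i\Pr[i\text{ is $j$-fresh}]\le H\eps_j^4n+o(1)\le2H\eps_j^4n$. By Markov's inequality, at most $\sum_j2H\eps_j^2n\le4H\eps_1^2n\le n/K$ steps are not typical.
\end{proof}

The next lemma is the main step of the proof.

\begin{lemma}\label{lem:silent}
If $\sigma$ is small enough, the following holds. Take any $K$ histories, and a typical step $i_k$ in the $k$-th one. Then for some $j\in[L]$, with probability at least $\eps_j/2$, none of $i_1,\dots,i_K$ exposes $x$ at level $r_j$.
\end{lemma}

\begin{proof}
\emph{Ordering the seeds.} The histories use at most $Kn$ seeds. Draw an arc from a used seed $\omega$ to a used seed $\omega'$ if some step with seed $\omega$ has $\omega'$ in its list. A cycle would give a closed walk of length at most $Kn$ in $\Gamma$. So we can number the used seeds $1,2,\dots$ in such a way that every arc leads to a smaller number. The \emph{position} of a step is the number of its seed. Let $\mathcal F_u$ be generated by the coordinates of the unused seeds and of the seeds numbered at most $u$.

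For a step at position $u$ with seed $\omega$ and smoothed profile $g$, put $\bar g^r=\E[g^r\mid\mathcal F_{u-1}]$. No seed numbered $u$ or higher is in the step's list, so $\|g^r-\bar g^r\|^2\le Kn\sigma$. The step \emph{hits} $x$ if $x_\omega=r$ and $\bar g^r(x)\ge\alpha/2$ for some $r\ge1$. Let $J(u)$ be the number of hits by steps of all histories at positions at most $u$. It is $\mathcal F_u$-measurable.

Call $x$ \emph{regular} if $|g^r(x)-\bar g^r(x)|\le\alpha/4$ for all steps and levels, and the sum in Lemma~\ref{lem:supply} is at most $7$ in all $K$ histories. A label is regular with probability $1-o(1)$. Each hit on a regular label contributes at least $\alpha/4$ to one of these sums. So a regular label is hit at most $28K/\alpha=H$ times.

\emph{An extremal event.} For $j\le L+1$, let $u_k(j)$ be the least $u\ge0$ such that at most $\eps_jn$ ancestors of $i_k$ have position greater than $u$. It is nondecreasing in $j$. For $y\in\{0,\dots,H+1\}^K$, define
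\[
E(y,j)=\{J(u_k(j))\ge y_k\text{ for all }k\},\qquad\mathcal Y_j=\{y:\Pr[E(y,j)]\ge\eps_j\}.
\]
Then $0\in\mathcal Y_1\subseteq\dots\subseteq\mathcal Y_{L+1}$. For small $\sigma$, these sets lie in $\{0,\dots,H\}^K$, which has $L$ elements. Hence $\mathcal Y_j=\mathcal Y_{j+1}$ for some $j\le L$. Fix this $j$, and renumber the histories so that $u_1(j)\le\dots\le u_K(j)$. Let $y$ be the lexicographically largest element of $\mathcal Y_j$, and put
\[
E_k=\{J(u_\ell(j))\ge y_\ell\text{ for all }\ell\le k\}.
\]
Then $E_k\in\mathcal F_{u_k(j)}$, $E_K\subseteq E_k$, and $\Pr[E_K]\ge\eps_j$.

\emph{Further hits are unlikely.} Let the $k$-th \emph{window} consist of the ancestors of $i_k$ with position in $(u_k(j),u_k(j+1)]$. Let $Y_k$ count its steps that hit $x$, and let $Z_k$ count its steps with $\bar g^{r_j}(x)\ge\alpha/2$. If $E_k$ occurs and $Y_k\ge1$, then $E(y',j+1)$ occurs for
\[
y'=(y_1,\dots,y_{k-1},y_k+1,0,\dots,0).
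\]
This vector is lexicographically larger than $y$, so it is not in $\mathcal Y_{j+1}$. Therefore $\E[\one_{E_k}Y_k]\le H\eps_{j+1}+o(1)$.

For a step in the window, the coordinate of its seed is independent of the pair $(\one_{E_k},\bar g^{r_j})$. Hence $\E[\one_{E_k}Y_k]\ge\pi_{r_j}\E[\one_{E_k}Z_k]$. Using $n\pi_{r_j}\ge\eps_j^5$ and Markov's inequality, for small $\sigma$ we get
\begin{equation}\label{eq:window}
\Pr\big[E_k,\ Z_k\ge\eps_j^5n/2\big]\le\frac{2H\eps_j^{13}+o(1)}{\eps_j^{10}}\le\eps_j^2.
\end{equation}

\emph{Using typicality.} Let $i'$ be a $j$-close ancestor of $i_k$. Every ancestor of $i_k$ whose position is at least that of $i'$ lies in $\Anc(i_k)\setminus\Anc(i')$, a set of at most $\eps_jn$ steps. So the position of $i'$ exceeds $u_k(j)$. Consequently, all but at most $\eps_{j+1}n$ of the $j$-close ancestors of $i_k$ lie in the window.

Suppose that $x$ is regular, and that $i_k$ exposes $x$ at level $r_j$ but is not $j$-fresh at $x$. Then $Z_k\ge(\eps_j^5-\eps_{j+1})n\ge\eps_j^5n/2$. By~\eqref{eq:window} and typicality,
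\[
\Pr[E_K,\ i_k\text{ exposes $x$ at level }r_j]\le2\eps_j^2+o(1).
\]
So none of the $K$ steps exposes $x$ with probability at least $\eps_j-2K\eps_j^2-o(1)\ge\eps_j/2$.
\end{proof}

From now on, $\sigma$ is fixed so that Lemmas~\ref{lem:typical} and~\ref{lem:silent} hold for every $\Theta$.

\begin{definition}
A function $z:X\to[0,1]$ is \emph{negligible} if some typical step $i$ of some history satisfies
\[
\E(z-4f_i^r)^+\le9\cdot2^{-r}\qquad\text{for all }r\in[\Lambda].
\]
For any $z:X\to[0,1]$, let $k(z)\in\{0,1,\dots,\infty\}$ be the least number of negligible functions whose sum is pointwise at least $z$. Put $\Phi(z)=\min\{1,k(z)/K\}$.
\end{definition}

The functional $\Phi$ is monotone, $\Phi(0)=0$, and $z\le z'+z''$ implies $\Phi(z)\le\Phi(z')+\Phi(z'')$. Negligible functions have $\Phi(z)\le1/K$. Every $z$ with $\E z\le9\cdot2^{-\Lambda}$ is negligible, as witnessed by a history whose profiles are all zero.

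\begin{corollary}\label{cor:one}
The constant function $1$ has $\Phi(1)=1$.
\end{corollary}

\begin{proof}
Otherwise, since $0$ is negligible, there are negligible $z_1,\dots,z_K$ with $\sum_kz_k\ge1$. Apply Lemma~\ref{lem:silent} to their witnessing steps, and let $f_k$ be the profile of the $k$-th step. Put $d=\sum_k\T(z_k-4f_k^{r_j})^+$. Then $\E d\le9K\eps_j^2$ and $1\le4\sum_k\T f_k^{r_j}+d$. If none of the steps exposes $x$ at level $r_j$, then $d(x)\ge1-4K\alpha=\frac12$. This has probability at most $18K\eps_j^2<\eps_j/2$, a contradiction.
\end{proof}

\subsection{The Instance}

The remaining parameters are chosen in the order $G,\kappa,|\Theta|,M$, each large in terms of those before it. The number $M$ is a multiple of $4n$. Put $\zeta=1/(Kn2^{\Lambda+3})$.

\paragraph{Items and types.} There are $M$ copies of each label, and these are the items. A copy $e$ of $x$ has \emph{weight} $w_e=\nu(x)/M$, so the weights sum to $1$. A bidder's type gives each item $e$ an independent \emph{role}:
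\begin{itemize}
\item \emph{wanted}, with probability $1/n$;
\item \emph{target}, with probability $1/2$;
\item \emph{probe} $(r,\ell)$, with probability $\zeta/G$ for each $r\in[\Lambda]$ and $\ell\in[G]$;
\item \emph{key} named $\theta$, with probability $\kappa w_e/|\Theta|$ for each $\theta\in\Theta$;
\item \emph{blank}, with the remaining probability.
\end{itemize}

\paragraph{The main interest.} For a bundle $S$, define
\[
z_S(x)=\min\Big\{1,\ \frac{4n}M\cdot\#\{\text{wanted copies of $x$ in }S\}\Big\}.
\]

\paragraph{The side interest.} A \emph{report} is a profile $\varphi$ with values in $\{0,1/G,\dots,1\}$. Since $|I_{\sigma/4}(\varphi)|\le N$, we can fix $\gamma(\varphi)\in\Gamma$ such that $(\theta,\gamma(\varphi))$ dominates all of $I_{\sigma/4}(\varphi)$, for every $\theta$. For a name $\theta$ and a report $\varphi$, let $\omega=(\theta,\gamma(\varphi))$. Define an additive function $a_{\theta,\varphi}$ by giving a copy $e$ of $x$ the value
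\[
a_{\theta,\varphi}(e)=nw_e\cdot
\begin{cases}
2^{r+1}&\text{if $e$ is a target and }x_\omega=r\ge1,\\
2^{r+1}&\text{if $e$ is a probe $(r,\ell)$ and }\ell\le G\varphi^r(x),\\
2^r&\text{if $e$ is a probe $(r,\ell)$ and }\ell>G\varphi^r(x),\\
0&\text{otherwise.}
\end{cases}
\]
Let $b(\varphi)=\zeta n\sum_r2^r(1-\frac12\|\varphi^r\|^2)$, so that $\zeta n\le b(\varphi)\le1/(4K)$. Set $h(S)=0$ if every item in $S$ is wanted. Otherwise set
\[
h(S)=\frac2K+\min\Big\{\frac2K,\ \max_{\theta,\varphi}\big(b(\varphi)+a_{\theta,\varphi}(S)\big)\Big\}.
\]
Here $\theta$ ranges over the names of the keys in $S$, and the maximum is $0$ if $S$ has no key. The probes will make the bidder report the price profile accurately. The random names will keep the seller from steering the choice of $\gamma$.

\paragraph{The valuation.} Let $v(t,S)=\Phi(z_S)+h(S)$. Both terms are monotone and depend only on the roles of the items in $S$. The first is subadditive because $z_{S\cup S'}\le z_S+z_{S'}$. The second is subadditive because it ignores wanted items and lies in $[2/K,4/K]$ on every set containing any other item. So $v$ is subadditive over independent items, and $v\le2$.

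\medskip
Given prices $p$, put $P_e=p_e/(nw_e)$. Let $\psi_r(P)=\min\{1,(2-2^{-r}P)^+\}$, which is $1$ for $P\le2^r$ and $0$ for $P\ge2^{r+1}$. The \emph{profile of $p$} is
\[
f^r(x)=\frac1M\sum_{e\text{ copy of }x}\psi_r(P_e).
\]

\begin{lemma}\label{lem:demand}
The parameters can be chosen so that the following holds for every price vector $p$, with profile $f$. With probability at least $1-1/(4Kn)$ over the type, every utility-maximizing bundle $S$ satisfies:
\begin{enumerate}
\item[(a)] $\E(z_S-4f^r)^+\le5\cdot2^{-r}$ for all $r\in[\Lambda]$.
\item[(b)] If $\E f^\Lambda\ge2^{-\Lambda}$, there is a seed $\omega$ that dominates all of $I_\sigma(f)$, whose name is on one of the bidder's keys, and such that $S$ contains at least $\frac M2(f^{x_\omega}(x)-\frac1n)$ copies of every label $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $o_M(1)$ denotes a quantity that tends to $0$ as $M\to\infty$, uniformly in $p$, when the other parameters are fixed. Consider any label, any role among wanted, target and the probes, and any function $F$ among $1$, $\psi_r$ and $(2^r-\cdot)^+$ with $r\le\Lambda+1$. By Chebyshev's inequality, with probability $1-o_M(1)$, simultaneously for all these choices,
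\begin{equation}\label{eq:lln}
\frac1M\sum_{\text{copies with that role}}F(P_e)=\Pr[\text{role}]\cdot\frac1M\sum_{\text{all copies}}F(P_e)\pm o_M(1).
\end{equation}
Assume this event. The bidder's problem separates into the wanted items and the rest.

\emph{Part (a).} The wanted items in $S$ cost at most $1$, because $\Phi\le1$. Those with $P_e>2^r$ therefore have total weight at most $2^{-r}/n$, and contribute at most $4\cdot2^{-r}$ to $\E z_S$. By~\eqref{eq:lln}, those with $P_e\le2^r$ contribute at most $4f^r(x)+o_M(1)$ to $z_S(x)$. This proves (a).

\emph{The surplus of a report.} By~\eqref{eq:lln}, under any $a_{\theta,\varphi}$ the targets are worth at most $\frac n2\sum_r\pi_r2^{r+1}+o_M(1)\le1/K+o_M(1)$ in total. The probes are worth at most $1/(2K)+o_M(1)$. Since $b\le1/(4K)$, the cap $2/K$ in the definition of $h$ is never reached. Define
\[
\Pi(\theta,\varphi)=b(\varphi)+\sum_e\big(a_{\theta,\varphi}(e)-p_e\big)^+.
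\]
We have $(2^{r+1}-P)^+-(2^r-P)^+=2^r\psi_r(P)$. So, up to $o_M(1)$ and a term depending only on $p$, the probes contribute $\zeta n\sum_r2^r\E[\varphi^rf^r]$ to $\Pi$. Let $F^r(x)$ be the average of $(2^{r+1}-P_e)^+$ over the copies of $x$. The targets contribute $\frac n2\sum_r\E[\one[x_\omega=r]F^r]\pm o_M(1)$, where $\omega=(\theta,\gamma(\varphi))$. Adding $b(\varphi)$ and completing the square,
\begin{equation}\label{eq:score}
\Pi(\theta,\varphi)=C(p)-\frac{\zeta n}2\sum_r2^r\|\varphi^r-f^r\|^2+\Delta(\omega)\pm o_M(1),
\end{equation}
where $C(p)$ depends only on $p$, and $\Delta(\omega)=\frac n2\sum_r\Cov(\one[x_\omega=r],F^r)$.

Let $\eta=\zeta n\sigma/16$. Let $\varphi_0$ be $f$ rounded to a report. Choose $G$ so large that the quadratic penalty of $\varphi_0$ in~\eqref{eq:score} is at most $\eta$.

\emph{Keys.} Suppose $\E f^\Lambda\ge2^{-\Lambda}$. Then the items with $P_e<2^{\Lambda+1}$ have total weight at least $2^{-\Lambda}$. Except with probability $\exp(-\kappa2^{-\Lambda})$, one of them is a key $e_0$. Let $\theta_0$ be its name. Its price is $o_M(1)$.

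For fixed $r$, the centered indicators $\one[x_\omega=r]-\pi_r$ are orthogonal and have norm at most $1$. Also $0\le F^r\le2^{\Lambda+1}$. Bessel's inequality and Cauchy--Schwarz give $\sum_\omega\Delta(\omega)^2\le n^2\Lambda^24^\Lambda$. So at most $B=n^2\Lambda^24^\Lambda/\eta^2$ seeds have $|\Delta(\omega)|>\eta$. Except with probability $\kappa B/|\Theta|$, none of their names is on any of the bidder's keys. Choosing $\kappa$, then $|\Theta|$, then $M$ large makes the total failure probability at most $1/(4Kn)$.

\emph{Part (b).} Let $S^\circ$ be the set of items in $S$ that are not wanted. The bidder could buy $e_0$ and all $e$ with $a_{\theta_0,\varphi_0}(e)>p_e$. Hence
\[
h(S^\circ)-p(S^\circ)\ge\frac2K+\Pi(\theta_0,\varphi_0)-o_M(1)>\frac2K,
\]
so $S^\circ$ contains a key. Let $(\theta,\varphi)$ attain the maximum in $h(S^\circ)$, and let $\omega=(\theta,\gamma(\varphi))$. The left side above is at most $2/K+\Pi(\theta,\varphi)$. By~\eqref{eq:score}, the quadratic penalty of $\varphi$ is at most $3\eta+o_M(1)\le4\eta$. Therefore $\|\varphi^r-f^r\|\le\sqrt\sigma/2$ for every $r$. The map $f\mapsto\Inf_{\omega'}(\T f)^{1/2}$ is a seminorm bounded by $\|f\|$. It follows that $I_\sigma(f)\subseteq I_{\sigma/4}(\varphi)$, so $\omega$ dominates all of $I_\sigma(f)$.

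Finally, $S$ contains every $e$ with $a_{\theta,\varphi}(e)>p_e$, since adding such an item would increase utility. If $x_\omega=r\ge1$, this includes every target copy of $x$ with $\psi_r(P_e)>0$. By~\eqref{eq:lln}, there are at least $M(f^r(x)/2-o_M(1))$ of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{Part (i).} Visit the bidders in order. For a payment of $1$, let each take up to $M/(4n)$ unsold copies of every label. At least $3M/4$ copies of each label always remain. So for large $M$, with probability at least $1/2$, the bidder finds $M/(4n)$ wanted copies of every label. These are worth $\Phi(1)=1$ by Corollary~\ref{cor:one}, and the bidder pays.

\emph{Part (ii).} If $|S|\le1$, then $\E z_S\le4n/M$, so $z_S$ is negligible and $v(t,S)\le5/K$. This settles mechanisms that give each bidder at most one item.

Now run any sequential two-part tariff. Each bidder's type is independent of the prices that bidder is shown. So Lemma~\ref{lem:demand} holds for all bidders except with probability $1/(4K)$. All keys of all bidders have distinct names except with probability $(n\kappa)^2/|\Theta|$, which is at most $1/(4K)$ for large $|\Theta|$. The two exceptional events together contribute at most $2n/(2K)=n/K$ to the expected welfare.

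Suppose that neither occurs. Call bidder $i$ \emph{active} if they pay the entry fee and the profile $f$ of their prices has $\E f^\Lambda\ge2^{-\Lambda}$. For an active bidder, let $f_i$ be this profile and let $\omega_i$ be the seed from Lemma~\ref{lem:demand}(b). Give the other bidders the zero profile and distinct unused seeds. Then (H1) and (H2) hold. Each label has only $M$ copies, so $\sum_i\frac M2(f_i^{x_{\omega_i}}(x)-\frac1n)\le M$, which is (H3). We have obtained a history.

Let $S_i$ be the bundle of bidder $i$. If $i$ is not active, then $S_i=\emptyset$, or Lemma~\ref{lem:demand}(a) gives $\E z_{S_i}\le9\cdot2^{-\Lambda}$. In both cases $z_{S_i}$ is negligible. If $i$ is active and step $i$ is typical, then $z_{S_i}$ is negligible by Lemma~\ref{lem:demand}(a). By Lemma~\ref{lem:typical}, at most $n/K$ bidders remain. Hence $\sum_i\Phi(z_{S_i})\le2n/K$. The side interests add at most $4n/K$. The expected welfare is therefore at most $7n/K$.
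\end{proof}

\appendix

\section{Missing Proofs in Section~\ref{sec:upper}}\label{app:upper}

\subsection{Proof of Lemma~\ref{lem:prev}}

The argument follows the reserve-price analysis in~\cite{CCW23}. Take random prices attaining $\PRev$. Let $O_{ij}$ be the event that $V_{ij}\ge p_{ij}$, that $V_{ik}<p_{ik}$ for all $k\ne j$, and that $V_{i'j}<p_{i'j}$ for all $i'\ne i$. By independence and union bounds,
\[
\sum_{i,j}\E\big[p_{ij}\one[O_{ij}]\big]\ge\tfrac45\cdot\tfrac23\,\PRev.
\]
Fix a realization of the prices for which $\sum_{i,j}p_{ij}\Pr[O_{ij}]\ge\frac8{15}\PRev$. In RPP, bidder $i$ buys item $j$ whenever $O_{ij}$ occurs. This proves the first claim.

For the second, set $r_{ij}=(1-\eps)p_{ij}$, where $\infty$ stands for any number above all values. Decrease $\eps$ so that no possible value of $V_{ij}$ lies in $[r_{ij},p_{ij})$. Fix an equilibrium of $\A^{(r)}_{\rm RP}$. Almost surely, no bidder $i$ wins an item $j$ with $V_{ij}<r_{ij}$. Indeed, subadditivity bounds the item's marginal value by $V_{ij}$, so abstaining on it would be strictly better.

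Suppose that, with positive probability, $O_{ij}$ occurs and $i$ does not win $j$. In that case almost surely no one else wins $j$ either, so all bidders abstain on it. Thus the other bidders all abstain on $j$ with positive probability. Moreover, some type of $i$ with $V_{ij}>r_{ij}$, and $V_{ik}<r_{ik}$ for all $k\ne j$, abstains on $j$ with positive probability. These bids almost surely win nothing, so they give utility at most $0$. Bidding $0$ on $j$ and abstaining elsewhere gives positive utility, a contradiction. Hence on $O_{ij}$, bidder $i$ almost surely wins $j$ and pays at least $r_{ij}$. \qed

\subsection{Proof of Lemma~\ref{lem:cp}}

We use backward induction on $i$. Suppose that $W_{i+1}$ is monotone. Then
\[
Y(R)=\max_{S\subseteq R}\big(v_i(t_i,S)+W_{i+1}(R\setminus S)\big)=W_{i+1}(R)+U_i(R)
\]
is monotone in $R$ for each $t_i$, and
\[
W_i(R)=\max_z\Big(W_{i+1}(R)+(z-W_{i+1}(R))^+\Pr[Y(R)\ge z]\Big).
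\]
For fixed $z$, the expression $w+(z-w)^+q$ is nondecreasing in $w$ and in $q\in[0,1]$. So $W_i$ is monotone.

Suppose also that $W_{i+1}(R)$ is the expected revenue from bidders $i+1,\dots,n$ when $R$ is unsold. Bidder $i$ buys exactly when $U_i(R)\ge e_i(R)$. Whichever bundle is bought, its price plus the expected later revenue equals $e_i(R)+W_{i+1}(R)$. So the expected revenue from bidders $i,\dots,n$ is $W_{i+1}(R)+\Mon(U_i(R))=W_i(R)$. \qed

\section{Missing Proof in Section~\ref{sec:lower}}\label{app:lower}

\begin{proof}[Proof of Lemma~\ref{lem:digraph}]
Let $Z$ be a set of size $1+N+\dots+N^D$. A vertex is a tuple $(z,B_1,\dots,B_D)$ with $z\in Z$, $B_d\subseteq Z\setminus\{z\}$ and $|B_d|\le N^d$. There is an arc from $(z,B)$ to $(z',B')$ if $z'\in B_1$ and $B'_d\subseteq B_{d+1}$ for all $d<D$.

A walk of length $d\in[D]$ from $(z,B)$ to $(z',B')$ forces $z'\in B_d$. So $z'\ne z$, and the walk is not closed.

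Given at most $N$ vertices, let $B_1$ be the set of their first coordinates, and let $B_{d+1}$ be the union of their $d$-th sets. Then $|B_d|\le N^d$, so some $z\in Z$ lies outside every $B_d$. The vertex $(z,B)$ has an arc to each of the given vertices.
\end{proof}

\end{document}
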